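# Convergence and complete asymptotics of pulled fronts in reaction–diffusion systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avery proved that, under marginal spectral stability assumptions, certain steep solutions of a reaction–diffusion system stay close to the pulled front. Under the same assumptions, and for a larger class of data, we prove that they converge to the front at the optimal rate $1/t$. We also prove that the front position has an asymptotic expansion to all orders, and we compute its $t^{-1/2}$ and $t^{-1}\log t$ terms. The results extend to the pushed-to-pulled transition. No comparison principle is used.

## 1. Introduction

### 1.1. Setting

Consider
$$u_t=Du_{xx}+f(u),\qquad u(x,t)\in\mathbb R^n,\quad x\in\mathbb R,\tag{1.1}$$
where $D$ has positive eigenvalues, $f$ is smooth and $f(0)=f(u_-)=0$. For $c,\eta>0$ put
$$A(\nu)=D(\nu-\eta)^2+c(\nu-\eta)+f'(0).$$
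Let $\omega\ge1$ be smooth, equal to $1$ for $x\le-1$ and to $e^{\eta x}$ for $x\ge1$. Write $x_\pm=\max(\pm x,0)$ and $\rho(x)=1+x_+$. The letters $C$ and $\theta$ denote large and small positive constants that may change from line to line.

We assume the following throughout.

**(H1)** Zero is an algebraically simple eigenvalue of $A(0)$, and it continues as
$$\Lambda(\nu)=d\nu^2+d_3\nu^3+\cdots,\qquad d>0.$$
Apart from this zero eigenvalue of $A(0)$, all eigenvalues of $A(\nu)$, $\nu\in i\mathbb R$, have negative real part.

Let $\mathbf e(\nu)=\mathbf e_0+\nu\mathbf e_1+\cdots$ and $\mathbf e^*(\nu)=\mathbf e_0^*+\cdots$ be analytic right and left eigenvectors for $\Lambda(\nu)$, real for real $\nu$, with $\mathbf e^*\mathbf e=1$.

**(H2)** There is a solution of $Dq''+cq'+f(q)=0$ with $q(-\infty)=u_-$. For some $k\in\{0,1\}$ and a suitable normalization of $\mathbf e$,
$$e^{\eta x}q(x)=x^k\mathbf e_0+k\mathbf e_1+O(e^{-\theta x}),\qquad x\to\infty.$$

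**(H3)** All eigenvalues of $D\nu^2+c\nu+f'(u_-)$, $\nu\in i\mathbb R$, have negative real part.

**(H4)** The operator $\mathcal L=\omega(D\partial_x^2+c\partial_x+f'(q))\omega^{-1}$ has no $L^2$ eigenvalue $\lambda\neq0$ with $\operatorname{Re}\lambda\ge0$. Every solution of $\mathcal Lv=0$ with $v=O(\rho)$ is a multiple of $\omega q'$.

For $k=1$ these are Hypotheses 1–4 of [A]; see §2.1 for (H4). The case $k=0$, excluded in [A], is the pushed-to-pulled transition of [AHS]. We set
$$p=k+\tfrac12 .$$

### 1.2. Known results

Under spectral assumptions alone, the best results are due to Avery and Scheel [AS2] for scalar equations of any order, and to Avery [A] for systems; see [ACR] for a recent account. They treat $k=1$ and data near an approximate solution, made of $q$ and a Gaussian tail. They prove that the solution stays $\varepsilon$-close to the front in a frame $ct-\frac3{2\eta}\log t+\mathrm{const}$. They do not prove that the error tends to zero.

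More is known for scalar second-order equations, where the comparison principle gives results for general step-like data. For Fisher–KPP:

- Bramson [B] proved convergence with the logarithmic delay; see also [HNRR].
- Nolen, Roquejoffre and Ryzhik [NRR] proved the $t^{-1/2}$ correction, which Ebert and van Saarloos [EvS] had predicted to be universal.
- Graham [Gr] proved the $t^{-1}\log t$ correction predicted by Berestycki, Brunet and Derrida [BBD1, BBD2], and the rate $1/t$. He gave a formal expansion to all orders.

At the transition, the delay $-\frac1{2\eta}\log t$ and the rate $1/t$ are known for classes of scalar equations [Gi, AHR1, AHR2, P].

### 1.3. Results

For $r>k+1$ and $L\ge1$ define
$$\tau=L^2+t,\qquad a(t)=(L^2/\tau)^{p},\qquad h(t,x)=a(t)\,\rho^k\,(1+\rho/\sqrt\tau)^{-k-r},$$
$$K(t,x)=\frac1{\sqrt{\pi dt}}\Big(\frac x{2dt}\Big)^ke^{-x^2/4dt}\,\mathbf 1_{x>0}.$$
We consider measurable data satisfying

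- **(D1)** $\|u_0-q\|_\infty\le\varepsilon$;
- **(D2)** $|\omega u_0|\le Mh(0,\cdot)$;
- **(D3)** $\int K(t,x)\,\mathbf e_0^*\,\omega u_0\,dx\ge a(t)/M$ for all $t\ge M$.

Condition (D3) says that the tail is positive on average. No particular shape of tail is required.

**Theorem 1 (convergence).** For each $r>k+1$ and $M\ge1$ there is $\varepsilon>0$ with the following property. If (D1)–(D3) hold for some $L\ge1/\varepsilon$, then the solution $u$ is global, and there is a smooth function
$$\sigma(t)=ct-\frac p\eta\log t+x_\infty+o(1)$$
such that $U(x,t)=u(x+\sigma(t),t)$ satisfies:

**(a)** $|\omega(U-q)|\le C\rho^k\min(1,\rho^2/t)$ for $t\ge1$, with $C=C(u_0)$.

**(b)** $U=q+t^{-1}q_1+o(t^{-1})$ in $L^\infty$, where $q_1$ does not depend on $u_0$. Moreover, $\inf_X\|u(\cdot+X,t)-q\|_\infty\asymp1/t$ as $t\to\infty$.

**(c)** $\sup_x\rho^{-k}\omega\,|U-e^{-x_+^2/4dt}q|\to0$ as $t\to\infty$.

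**Theorem 2 (complete expansion).** In Theorem 1, suppose that $\rho^{\bar r}\omega u_0$ is bounded for some $\bar r\ge r$. Put $N_*=(\bar r-k-1)/2$. There are polynomials $P_j$ such that, for every $N\in(0,N_*)$,
$$\sigma(t)=ct-\frac p\eta\log t+x_\infty+\sum_{1\le j\le2N}\frac{P_j(\log t)}{t^{j/2}}+O(t^{-N}).$$
The expansion may be differentiated any number of times. If $\bar r>k+2$, then $P_1=\sigma_1$. If $\bar r>k+3$, then $P_2(\log t)=\sigma_2\log t+\mathrm{const}$. The coefficients are:

| | $\sigma_1$ | $\sigma_2$ |
|---|---|---|
| pulled, $k=1$ | $-\dfrac{3\sqrt\pi}{\eta^2\sqrt d}$ | $\dfrac9{8\eta^3d}\Big(5-6\log2-\dfrac{\eta d_3}d\Big)$ |
| transition, $k=0$ | $-\dfrac{\sqrt\pi}{2\eta^2\sqrt d}$ | $\dfrac1{8\eta^3d}\Big(2-2\log2-\dfrac{\eta d_3}d\Big)$ |

In particular, the expansion holds to all orders when $u_0$ vanishes for large $x$.

**Proposition 3 (admissible data).** Theorems 1 and 2 apply to:

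1. every $u_0=\chi_0q+g$ with $\mathbf 1_{x\le L}\le\chi_0\le\mathbf 1_{x\le2L}$, $L\ge L_0$ and $\|\rho^r\omega g\|_\infty<\varepsilon_0$, where $L_0$ and $\varepsilon_0>0$ depend only on $r$, the system and the front;
2. every datum in the sets $\mathcal U_\varepsilon$ of [A, Theorem 1], for small $\varepsilon$.

The first class is open in the weighted norm and contains the front with its tail simply cut off.

The results thus improve [A] in four ways: convergence at the optimal rate, the expansion of the position, a larger class of data, and the case $k=0$. To my knowledge, a proof of the expansion to all orders, and of its coefficients at the transition, is new even for $n=1$. Credit for predicting the coefficients belongs to [EvS, BBD1, BBD2]. As in [A], the results are local, because of (D1).

*Remark.* The stability argument in [A, §6] compares $u$ with the approximate solution in the weight $\omega/\rho$. Theorem 1 of [A] is printed with $q$ in place of that approximate solution. This replacement is not possible on the whole line: at a fixed time $\omega U/\rho\to0$ as $x\to\infty$, while $\omega q/\rho\to\mathbf e_0$. This is why (c) contains a Gaussian factor.

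**Method.** We construct no approximate solution. A change of variables makes the front position a function of the amplitude of an almost linear flow (§3). Angenent's time-dilation trick [An] then bounds all time derivatives. These bounds allow us to invert rigorously a version for systems of the Laplace transform identity of [BBD2] (§4).

## 2. Linear estimates

We expand the resolvent in $\sqrt\lambda$, as in [FH, AS1], but we need more precise kernel bounds.

By (H3), $q\to u_-$ exponentially. By the equation for $q$, the expansion in (H2) may be differentiated. Put $\phi=-\omega q'/\eta$. Then $\mathcal L\phi=0$, and as $x\to\infty$,
$$\phi=\omega q-\frac k\eta\mathbf e_0+O(e^{-\theta x}),\qquad\phi'=k\mathbf e_0+O(e^{-\theta x}).\tag{2.1}$$
Fix a real $\psi\in C_c^\infty((-\infty,-1))$ such that $\ell(v)=\int\psi\cdot v$ satisfies $\ell(\phi)=1$. Let $\Pi v=v-\ell(v)\phi$.

### 2.1. The eigenvalue equation

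Write $\mathcal Lv=\lambda v$ as $Y'=B(x,\lambda)Y$ with $Y=(v,v')$. The matrix $B$ converges exponentially to limits $B_\pm(\lambda)$.

We use the conjugation lemma [MZ]. For small $\lambda$, it provides matrices $T_\pm(x,\lambda)$ on $\pm x\ge0$ such that $T_\pm^{-1}Y$ solves the constant system with matrix $B_\pm$. These matrices are analytic in $\lambda$, and they and their inverses are $I+O(e^{-\theta|x|})$.

By (H1) and (H3), the matrices $B_\pm(\lambda)$ are hyperbolic for $\operatorname{Re}\lambda\ge0$, except for $B_+(0)$. Letting $\lambda\to+\infty$ shows that their stable spaces have dimension $n$.

Put $\lambda=d\gamma^2$. For small $\gamma$, the matrix $B_+$ has two small eigenvalues $\nu_\pm=\pm\gamma+O(\gamma^2)$, the roots of $\Lambda(\nu)=\lambda$. It also has $n-1$ strongly stable and $n-1$ strongly unstable eigenvalues. With $V(\nu)=(\mathbf e(\nu),\nu\mathbf e(\nu))$, the vectors
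$$V_1=V(\nu_-),\qquad V_2=\frac{V(\nu_+)-V(\nu_-)}{\nu_+-\nu_-}$$
are analytic in $\gamma$. At $\gamma=0$ they equal $(\mathbf e_0,0)$ and $(\mathbf e_1,\mathbf e_0)$. On $x\ge0$ decompose $T_+^{-1}Y=Y_1V_1+Y_2V_2+Y_s+Y_u$. Then
$$Y_1'=\nu_-Y_1+Y_2,\qquad Y_2'=\nu_+Y_2,\qquad Y_{s,u}'=B_+Y_{s,u}.\tag{2.2}$$

Let $\mathcal E(\lambda)$ be the $n$-dimensional space of solutions that decay at $-\infty$. An element of $\mathcal E(0)$ is $O(\rho)$ if $Y_u=0$, and grows exponentially otherwise. It is bounded exactly when both $Y_u$ and $Y_2$ vanish. So for $k=1$, the second part of (H4) is equivalent to the absence of bounded solutions, as assumed in [A].

By (H4), the map $\mathcal E(0)\ni Y\mapsto Y_u(0)$ has a one-dimensional kernel, so it is onto. For small $\lambda$ this map therefore has an analytic right inverse. Its kernel is spanned by a solution $(\phi_\lambda,\phi_\lambda')$, analytic in $\lambda$, with $\phi_0=\phi$ and $\ell(\phi_\lambda)=1$. The coordinate $Y_2(0)$ of this solution is
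$$b(\gamma)=\gamma^{1-k}(1+O(\gamma)).\tag{2.3}$$
For $k=1$ this follows from (2.1). For $k=0$, note that the spectral projection onto $\operatorname{span}(V_1,V_2)$ is analytic in $\lambda$. The projected solution at $x=0$ is therefore $V(0)+O(\gamma^2)=V_1-\nu_-V_2+O(\gamma^2)$.

**Lemma 4.** Let $N\ge0$ and $|g|\le\rho^N$. There is a unique $v=:\mathcal L^{-1}g$, bounded by a multiple of some power of $\rho$, with $\mathcal Lv=g$ and $\ell(v)=0$. It satisfies
$$|v|+\rho|v'|\le C_N\rho^{N+2}.$$

*Proof.* Take a bounded solution on $x\le0$, using the hyperbolicity of $B_-$. Add an element of $\mathcal E(0)$ so that $Y_u(0)$ has the value for which $Y_u=O(\rho^N)$. Integrating the inhomogeneous version of (2.2) forward gives
$$Y_s=O(\rho^N),\qquad Y_2=O(\rho^{N+1}),\qquad Y_1=O(\rho^{N+2}).$$
Since $V_1=(\mathbf e_0,0)$, the coordinate $Y_1$ enters $v'$ only through $T_+-I$. Finally apply $\Pi$. Uniqueness follows from the description of $\mathcal E(0)$. ∎

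### 2.2. The kernel of the semigroup

For $R>0$ let
$$E_R(x,y)=\exp\big(-\theta|x-y|/R-\theta|x_--y_-|\big).$$

**Lemma 5.** For $t>0$, $R=\sqrt t$, and $z$ in a fixed complex neighbourhood of $1$, the kernel $\mathcal G=\mathcal G(zt,x,y)$ of $e^{zt\mathcal L}$ satisfies
$$|\mathcal G|+t|\mathcal L_x\mathcal G|\le\frac CR\min\Big(1,\frac{\rho(x)}R,\frac{\rho(y)}R\Big)^kE_R,\tag{2.4}$$
$$|\partial_x\mathcal G|\le CR^{-2}(1+Re^{-\theta x_+})E_R.\tag{2.5}$$
For $t\ge1$,
$$|\ell(\mathcal G(t,\cdot,y))-K(t,y)\mathbf e_0^*|\le Ct^{-p}\rho(y)^{k-1}E_R(0,y).\tag{2.6}$$

*Proof.* Let $G_\lambda$ be the kernel of $(\lambda-\mathcal L)^{-1}$. We claim that, in a sector $|\arg\lambda|\le\vartheta$ with $\vartheta>\pi/2$, and now with $R=|\lambda|^{-1/2}$,
$$|G_\lambda|\le CR^{1-k}\min(R,\rho(x),\rho(y))^kE_R,\qquad|\partial_xG_\lambda|\le C(1+Re^{-\theta x_+})E_R.\tag{2.7}$$

*Large and intermediate $\lambda$.* Exponential dichotomies persist under uniformly small perturbations [C]. For large $\lambda$, rescaling $x$ gives a small perturbation of the hyperbolic system $Dv''=e^{i\arg\lambda}v$, and (2.7) follows. For $\lambda\ne0$ with $\operatorname{Re}\lambda\ge0$, the half-line dichotomies combine to one on $\mathbb R$ by (H4). Persistence and compactness give (2.7) on any fixed annulus, for $\vartheta$ close to $\pi/2$.

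*Small $\lambda$.* Here $\pm\operatorname{Re}\nu_\pm\ge\theta/R$. The matrix $Y=(G_\lambda,\partial_xG_\lambda)(\cdot,y)$ must solve the system for $x\ne y$, decay at both ends, and jump by $(0,-D^{-1})$ at $y$. For $y>0$ let $J_1,J_2,J_s,J_u$ be the coordinates of this jump. For $y<0$ set them to zero. They are bounded and analytic in $\gamma$.

The functional $d^{-1}\mathbf e_0^*(Dv'+A'(0)v)$ is a left null vector of $B_+(0)$. It equals $1$ on $(\mathbf e_1,\mathbf e_0)$, by the $\nu^2$ term of $A\mathbf e=\Lambda\mathbf e$. It is therefore the coordinate along $V_2$ at $\gamma=0$. Hence
$$J_2|_{\gamma=0}=-d^{-1}\mathbf e_0^*+O(e^{-\theta y})\qquad(y>0).$$

On $x\ge0$, decay forces
$$Y_2=-e^{\nu_+(x-y)}J_2\mathbf 1_{x<y},\qquad Y_u=-e^{B_+(x-y)}J_u\mathbf 1_{x<y}.$$
On $x\le0$, use the Green's function of $B_-$ and the right inverse from §2.1. They give a solution $Y^\flat$ with this value of $Y_u(0)$, and with the required jump if $y<0$. It is analytic in $\gamma$ and $O(e^{-\theta|x-y|})$.

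Thus $Y=Y^\flat+(\phi_\lambda,\phi_\lambda')\Omega$ on $x\le0$, for a row vector $\Omega$. Matching $Y_2(0)$ gives $b\Omega=-e^{-\nu_+y}J_2-Y_2^\flat(0)$. By (2.3),
$$\Omega=\gamma^{k-1}\Big[d^{-1}e^{-\gamma y}\mathbf e_0^*\mathbf 1_{y>0}+\Omega_0(y)+O\big(|\gamma|E_R(0,y)\big)\Big],\tag{2.8}$$
where $\Omega_0=O(e^{-\theta|y|})$ does not depend on $\gamma$. This proves (2.7) for $x\le0$, and shows that $|Y(0)|\le CR^{1-k}E_R(0,y)$.

For $x>0$,
$$Y_1=e^{\nu_-x}Y_1(0)+e^{\nu_-(x-y)}J_1\mathbf 1_{x>y}+\int_0^{\min(x,y_+)}e^{\nu_-(x-x')}Y_2(x')\,dx'.$$
Integrating $Y_s$ forward in the same way, we get
$$|Y_1|\le C\big(R^{1-k}+\min(R,x,y_+)\big)E_R,\qquad|Y_2|+|Y_s|+|Y_u|\le C(1+R^{1-k}e^{-\theta x})E_R.$$
The lower block of $T_+V_1$ is $O(R^{-1}+e^{-\theta x})$. This completes the proof of (2.7).

*Inversion.* Integrate $e^{zt\lambda}G_\lambda$ over the boundary of $\{|\arg\lambda|\le\vartheta,\ |\lambda|\ge1/t\}$. The right sides of (2.7) increase with $R$, and $\int|\lambda^je^{zt\lambda}|\,|d\lambda|\le C_jt^{-1-j}$ for $j\geq0$. This gives (2.4) and (2.5).

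Finally, $\ell(G_\lambda(\cdot,y))$ has the form (2.8), with another $\Omega_0$. Its first term is the Laplace transform of $K\mathbf e_0^*$. The second contributes $0$ if $k=1$, and $O(t^{-1/2}e^{-\theta|y|})$ if $k=0$. The third contributes $O(t^{-1-k/2}E_{\sqrt t}(0,y))$. Decreasing $\theta$ gives (2.6). ∎

### 2.3. A majorant

Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Define
$$\xi(x,t)=\frac k\eta(\mathbf e_0+\mathbf e_1\partial_x)\big[\chi(x/\sqrt\tau)\big],\qquad\zeta=\phi'+\xi_x-\eta\xi.$$
The purpose of $\xi$ is to cancel the constant in (2.1) far ahead of the front. Uniformly in $L\ge1$,
$$|\omega q-\phi-\xi|+|\zeta|\le\frac{Ch}{a\rho},\qquad|\xi_t|+|\mathcal L\xi|\le\frac{Ch}{a\tau^{3/2}}.\tag{2.9}$$
The first bound follows from (2.1). For the second, use $\mathcal L=A(\partial_x)+O(e^{-\theta x})$ on $x\ge1$, together with $A(0)\mathbf e_0=0$ and $A(0)\mathbf e_1+A'(0)\mathbf e_0=0$.

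**Lemma 6.** Let $0\le t'<t$, $|g|\le h(t',\cdot)$ and $v=e^{z(t-t')\mathcal L}g$, with $z$ as in Lemma 5. Uniformly in $L\ge1$,
$$|v|\le Ch(t,\cdot),\qquad|\Pi v|\le\frac{Ca(t)\rho^3}{1+t-t'},\qquad|v'-\ell(v)\zeta(\cdot,t)|\le\frac{Ch(t,\cdot)}{\sqrt{t-t'}}.$$

*Proof.* Put $R=\sqrt{t-t'}$, $R_0=\sqrt{L^2+t'}$ and $H_R=R^{-2p}\rho^k(1+\rho/R)^{-k-r}$. Then $h(t',\cdot)=L^{2p}H_{R_0}$ and $h(t,\cdot)\asymp L^{2p}H_{\max(R,R_0)}$. We first show
$$|v|+R^2|\mathcal Lv|\le Ch(t,\cdot).\tag{2.10}$$

For $R'\ge R$, the ratio of the values of $R'+\rho$ at $x$ and $y$ is at most $1+|x-y|/R$. So the kernel $R^{-1}E_R$ preserves products of powers of such weights, up to a constant.

If $R\le R_0$, apply this to
$$H_{R_0}\le R_0^{-2p}(R+\rho)^k(1+\rho/R_0)^{-k-r}.\tag{2.11}$$
Since $\min(1,\rho/R)(R+\rho)\le2\rho$, the bound (2.4) gives (2.10).

If $R>R_0$, split the time interval in half. On the first half use the factor $\rho(y)^k$ in (2.4). Since $r>k+1$, we have $\int_0^\infty\rho^kH_{R_0}\le C$. On $y<0$ we have $H_{R_0}\le1$, and $e^{-\theta|x_--y_-|}$ is integrable. So the part of $H_{R_0}$ where $\rho(y)\le R$ contributes at most $CR^{-k-1}e^{-\theta x_+/R}$. Where $\rho\ge R$,
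$$H_{R_0}\le R_0^{r-k-1}\rho^{-r}\le CR^{-k-1}(1+\rho/R)^{-r}.$$
At half time the solution is therefore bounded by $CL^{2p}R^{-k-1}(1+\rho/R)^{-r}$. This is a multiple of the right side of (2.11) with $R_0=R$, and the first case completes (2.10).

Lemma 4 now gives $|\Pi v|+\rho|(\Pi v)'|\le Ca\rho^{k+2}/R^2$. Together with $|\Pi v|\le Ca\rho^k$, this proves the second estimate. It also proves the third where $\rho\le R$, since $\zeta=\phi'$ there.

Where $\rho\ge R$, (2.5) reads $|\partial_x\mathcal G|\le CR^{-2}E_R$. The argument for (2.10) then gives $|v'|\le Ch/R$, and (2.9) gives $|\ell(v)\zeta|\le Ch/R$. ∎

## 3. The nonlinear problem

### 3.1. A change of variables

Write
$$\sigma=ct+s(t),\qquad U=u(\cdot+\sigma,t),\qquad w=\omega(U-q),$$
and impose the phase condition $\ell(w)=0$. Let $m=\eta-\omega'/\omega$, which vanishes for $x\ge1$. Let
$$\mathcal N(w)=\omega\,[f(q+w/\omega)-f(q)]-f'(q)w.$$
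Equation (1.1) becomes
$$w_t=\mathcal Lw-\eta\dot s\,(w+\phi)+\dot s\,(w_x+mw)+\mathcal N(w).\tag{3.1}$$
Applying $\ell$ gives
$$\dot s=\beta(w):=\frac{\ell(\mathcal Lw+\mathcal N(w))}{\eta-\ell(w_x)}.$$
The derivatives can be moved onto $\psi$. So $\beta$ is a smooth function of small $w\in L^\infty(-\infty,0)$, with $\beta(0)=0$.

With $s_0=s(0)$, set
$$\alpha=e^{\eta(s-s_0)},\qquad Z=\alpha\,(w+\phi+\xi).$$
Both unknowns can be recovered from $Z$:
$$\alpha=\ell(Z),\qquad w=\Pi Z/\alpha-\xi.\tag{3.2}$$
Using $\mathcal L\phi=0$ and $\alpha(w_x+\eta\xi)=Z_x-\alpha\zeta$, we obtain the case $z=1$ of
$$Z_t=z\mathcal LZ+F_z(Z),\tag{3.3}$$
where
$$F_z(Z)=z\beta(w)\,[Z_x-\alpha\zeta+m\Pi Z]+z\alpha\mathcal N(w)+\alpha(\xi_t-z\mathcal L\xi).$$
For other $z>0$, (3.3) is the equation for $\alpha(zt)\,(w(zt)+\phi+\xi(t))$.

### 3.2. The initial data

By (D1), $\ell(u_0(\cdot+s)-q)=-\eta s+O(s^2+\varepsilon)$. This function has a zero $s_0=O(\varepsilon)$. Put
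$$Z_0=\omega\,(u_0(\cdot+s_0)-q)+\phi+\xi(\cdot,0),\qquad Z^{\rm lin}(t)=e^{t\mathcal L}Z_0.$$
By (D2) and (2.9),
$$|Z_0|\le CMh(0,\cdot),\qquad Z_0=e^{-\eta s_0}(\omega u_0)(\cdot+s_0)+O\big(Mh(0,\cdot)/\rho\big).\tag{3.4}$$

Let $\rho_L=\min(\rho,L)$. For $t\ge1$ and $R=\min(\sqrt t,L)$, direct integration gives
$$\int t^{-p}\rho^kE_{\sqrt t}(0,y)\,\rho_L^{-1/2}h(0,y)\,dy\le Ct^{-p}R^{2k+1/2}\le CR^{-1/2}a(t).\tag{3.5}$$

**Lemma 7.** For each fixed $T$, $\sup_{t\le T}\|\rho^{-3}(Z^{\rm lin}(t)-\phi)\|_\infty\to0$ as $\varepsilon\to0$, uniformly over the data of Theorem 1. For small $\varepsilon$, we have $\ell(Z^{\rm lin}(t))\ge a(t)/(2M)$ for all $t\ge0$.

*Proof.* We have $|Z_0-\phi|\le CM\rho$ everywhere, and $|Z_0-\phi|\le C\varepsilon\omega$ for $x\le L$. Hence $\rho^{-3}(Z_0-\phi)\to0$ uniformly. The first claim follows from (2.4) and $e^{t\mathcal L}\phi=\phi$.

By the explicit form of $K$, (2.6) remains true with $K(t,y+s_0)$ in place of $K(t,y)$. Also $K(t,y+s_0)\le Ct^{-p}\rho^kE_{\sqrt t}(0,y)$. So (3.4) and (3.5) give
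$$\ell(Z^{\rm lin}(t))=e^{-\eta s_0}\int K\,\mathbf e_0^*\omega u_0\,dx+O\big(M\min(\sqrt t,L)^{-1/2}a\big).$$
By (D3), the second claim holds for $t\ge T$, with $T$ depending on $M$. For $t\le T$ it follows from the first claim. ∎

**Proof of Proposition 3.** In both cases, (D2) and
$$\mathbf e_0^*\omega u_0\ge\theta x^k\mathbf 1_{x\le L}-C\rho_L^{-1/2}h(0,x)\qquad(x>0)\tag{3.6}$$
hold with constants independent of $L$. In case 1 this follows from (H2) and $\rho^{-r}\le C\rho_L^{-1/2}h(0,\cdot)$.

In case 2, take $L=\sqrt T$ and $r=2+\mu$, with $T$ and $\mu$ as in [A]; there $T\to\infty$ as $\varepsilon\to0$. By definition, $\omega u_0=v^{\rm app}+O(\varepsilon\rho^{-r})$. Here $v^{\rm app}=\omega q$ for $x\le T^\mu$, and
$$v^{\rm app}=xe^{-x^2/4dT}\mathbf e_0+O(e^{-\theta x^2/T})\qquad(x\ge T^\mu).$$
This gives (D2) and (3.6).

Since $\int_0^LKx^k\,dx\ge\theta a(t)$, the bounds (3.5) and (3.6) give (D3) for a fixed large $M$ and all large $L$. With $M$ fixed, (D1) holds once $L$ is large and the perturbation is small. ∎

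### 3.3. Global estimates

**Proposition 8.** Under the assumptions of Theorem 1, the solution is global, $\alpha\asymp a$ and $|Z|\le Ch$. For $t\ge1$ and every $j\ge0$,
$$\begin{gathered}|(t\partial_t)^j\alpha|\le C_jt^{-p},\qquad|(t\partial_t)^jw|\le C_j\min(\rho^k,t^{-3/4}\rho^3),\\|(t\partial_t)^jw_x|\le C_jt^{-1/2}\rho^k.\end{gathered}\tag{3.7}$$
The constants $C_j$ may depend on $u_0$.

*Proof.* We choose a small $\kappa\in(0,1)$ depending on $M$ and $r$, and then $\varepsilon$ depending also on $\kappa$. The constants $C$ and $C_M$ below do not depend on $\kappa$ or $L$.

**Step 1: a time weight.** Let $\delta(t)=\kappa(1+t)^{-3/4}e^{-b_1(t_1-t)_+}$. For suitable $t_1$ and $b_1$,
$$\int_0^t\frac{\delta(t')\,dt'}{(1+t-t')\sqrt{t'}}\le\kappa\,\delta(t).$$
Indeed, the integral is at most $C\kappa/(1+t)$ for every $b_1\geq0$. This suffices for $t\ge t_1$ if $t_1$ is large. For $t\le t_1$ the integral is at most $C(t_1)b_1^{-1/2}\delta(t)$, and we take $b_1$ large. We also have
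$$\int_0^\infty\frac{\delta(t')\,dt'}{\sqrt{t'}}\le C\kappa,\qquad\int_0^t\frac{\delta(t')\,dt'}{\sqrt{t'(t-t')}}\le\frac{C\kappa}{\sqrt t}.$$
For large $L$, moreover, $\tau^{-1}\le\delta\le t^{-1/2}$.

**Step 2: function spaces.** Let $\mathcal X$ and $\mathcal Y$ be the Banach spaces of continuous functions on $\mathbb R\times(0,\infty)$, with $Z_x$ also continuous for $Z\in\mathcal X$, normed by
$$\|Z\|_{\mathcal X}=\sup\Big(\frac{|Z|}h+\frac{|\Pi Z|}{a\delta\rho^3}+\frac{\sqrt t\,|Z_x-\ell(Z)\zeta|}h\Big),\qquad\|F\|_{\mathcal Y}=\sup\frac{\sqrt t\,|F|}{\delta h}.$$
By Lemma 6 and Step 1, the operator $\mathcal D_zF=\int_0^te^{z(t-t')\mathcal L}F(t')\,dt'$ satisfies
$$\|\mathcal D_z\|_{\mathcal Y\to\mathcal X}\le C\kappa.$$

Also $\|Z^{\rm lin}\|_{\mathcal X}\le CM$ for small $\varepsilon$. Lemma 6 gives this for the first and third terms of the norm. It gives it for the second term when $t\ge T(\kappa)$, since then $(1+t)^{-1}\le\delta$. For $t\le T(\kappa)$, use Lemma 7.

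**Step 3: contraction.** By Lemma 7, on a closed ball $\mathcal B$ of radius $\theta/M$ about $Z^{\rm lin}$ we have $a/(4M)\le\ell(Z)\le CMa$. Define $\alpha$ and $w$ by (3.2). Since $|\xi|\le C\rho^3/\tau\le C\delta\rho^3$, the quantities
$$\frac\alpha a,\qquad\frac a\alpha,\qquad\frac w{\delta\rho^3},\qquad\frac{\sqrt t\,(Z_x-\alpha\zeta+m\Pi Z)}h$$
are smooth functions of $Z\in\mathcal B$ with values in $L^\infty$. They and their first derivatives are bounded by $C_M$.

For small $\kappa$, the denominator of $\beta$ is at least $\eta/2$. By Taylor's formula with integral remainder, $\beta(w)/\delta$ and $\omega\mathcal N(w)/(\delta^2\rho^6)$ then have the same properties. Furthermore,
$$a\delta^2\rho^6/\omega\le C\delta t^{-1/2}h,\qquad\tau^{-3/2}\le\delta t^{-1/2}.$$
With (2.9), this shows that $(Z,z)\mapsto F_z(Z)\in\mathcal Y$ is smooth, and that $\|F_z\|+\|D_ZF_z\|\le C_M$ on $\mathcal B$.

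For small $\kappa$, the map $Z\mapsto Z^{\rm lin}+\mathcal D_1F_1(Z)$ therefore sends $\mathcal B$ into its interior and has Lipschitz constant at most $1/2$. So it has a fixed point.

**Step 4: time dilation.** For complex $z$ near $1$, the operators $\mathcal D_z$ and the functions $e^{zt\mathcal L}Z_0\in\mathcal X$ are bounded uniformly in $z$, by Lemma 6. They are pointwise holomorphic in $z$, hence holomorphic in norm by Cauchy's estimates. The implicit function theorem continues the fixed point to a smooth family $Z^z\in\mathcal X$, for real $z$ near $1$, with
$$Z^z=e^{zt\mathcal L}Z_0+\mathcal D_zF_z(Z^z).$$

Each $Z^z$ solves (3.3) in distributions, with initial value $Z_0$. Define $\alpha^z,w^z$ by (3.2), and let $s^z=s_0+\eta^{-1}\log\alpha^z$. Applying $\ell$ to (3.3) gives $\dot s^z=z\beta(w^z)$. Reversing §3.1 then shows that
$$(q+w^z/\omega)\big(x-czt-s^z(t),\,t\big)$$
is the value at time $zt$ of a bounded solution of (1.1) with datum $u_0$. Bounded solutions are unique, so this is $u(x,zt)$.

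Both $s^z(t)$ and $s^1(zt)$ are continuous branches of simple zeros of the same phase condition, and both start at $s_0$. They therefore agree. Thus $\alpha^z(t)=\alpha(zt)$ and $w^z(t)=w(zt)$.

Differentiating in $z$ at $z=1$ gives (3.7). For the last bound, use $w_x=(Z_x-\alpha\zeta)/\alpha-\eta\xi$ and $|\xi|\le Ck\rho/\sqrt t$. ∎

From now on constants may depend on $u_0$. By Proposition 8, $e^{\eta s}\asymp t^{-p}$ and $(t\partial_t)^j\dot s=O(1/t)$ for all $j$. Rewrite (3.1) as
$$w=\mathcal L^{-1}\big[\eta\dot s\phi+w_t-\dot s\,(w_x+(m-\eta)w)-\mathcal N(w)\big].\tag{3.8}$$
The bracket and all its $t\partial_t$ derivatives are $O(\rho^k/t)$. Lemma 4 gives
$$|(t\partial_t)^jw|+\rho\,|(t\partial_t)^jw_x|\le C_j\rho^{k+2}/t.\tag{3.9}$$
Together with (3.7), this proves **Theorem 1(a)**.

## 4. Proof of Theorem 2

Let $S^\mu$ be the space of smooth functions on $t\ge1$ with
$$(t\partial_t)^jg=O(t^{\mu+\epsilon})\qquad\text{for all }j\ge0,\ \epsilon>0.$$
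For functions of $(x,t)$, we require these bounds in the norm $\sup_x\rho^{-N}(|g|+|g_x|)$ for some $N$. Thus $s\in S^0$, $e^{\eta s}\in S^{-p}$ and $w\in S^{-1}$.

### 4.1. The profile in terms of the position

**Lemma 9.** We have $w-\eta\dot s\,\mathcal L^{-1}\phi\in S^{-2}$. For every integer $N\ge1$, $w$ equals, modulo $S^{-N}$, a polynomial in $\dot s,\ddot s,\dots$ without constant term. Its coefficients are functions of $x$ that are bounded, with their first derivatives, by multiples of powers of $\rho$.

*Proof.* For $N=1$ take the zero polynomial $w_1$. Suppose $w-w_N\in S^{-N}$. In the bracket of (3.8), each occurrence of $w$ is differentiated in time, multiplied by $\dot s$, or at least quadratic. By Lemma 4, replacing $w$ by $w_N$ therefore changes the right side by an element of $S^{-N-1}$. So does replacing $\mathcal N$ by its Taylor polynomial of degree $N$. This defines $w_{N+1}$. The first step gives $w_2=\eta\dot s\,\mathcal L^{-1}\phi$. ∎

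### 4.2. Transforms

From now on $\lambda\in i\mathbb R\setminus\{0\}$ is small, $\gamma=\sqrt{\lambda/d}$ is the principal root, and $\nu=\nu_+(\gamma)$. Thus $\Lambda(\nu)=\lambda$ and $\operatorname{Re}\nu\ge|\nu|/2$. For $g\in S^{-1/4}$ define the improper integral
$$\mathcal Tg(\lambda)=\int_0^\infty\chi(t)g(t)e^{-\lambda t}\,dt.$$
We use the following spaces.

- $\mathcal C^\mu$ consists of the germs at $\lambda=0$ with $(\lambda\partial_\lambda)^jF=O(|\lambda|^{\mu-\epsilon})$ for all $j\ge0$, $\epsilon>0$.
- $\mathcal A$ is the span of $t^{-j/2}\log^lt$ with integers $j,l\ge0$.
- $\hat{\mathcal A}$ is the span of $\lambda^{j/2}\log^l\lambda$ with integers $j\ge-1$, $l\ge0$.
- $\hat{\mathcal A}_0\subset\hat{\mathcal A}$ is the span of the terms with $l=0$.

The next lemma collects standard facts, with proofs for completeness.

**Lemma 10.** Let $g\in S^{-1/4}$ and $\mu\ge-3/4$.

1. $g\in S^{-1-\mu}$ if and only if $\mathcal Tg\in\mathbb C[\lambda]+\mathcal C^\mu$.
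2. For a polynomial $P\ne0$, $\mathcal T[t^{-1-\mu}P(\log t)]$ equals $\lambda^\mu\tilde P(\log\lambda)$ plus an entire function. Here $\deg\tilde P=\deg P+1$ if $\mu$ is an integer, and $\deg\tilde P=\deg P$ otherwise.
3. $g\in\mathcal A+S^{-1-\mu}$ if and only if $\mathcal Tg\in\hat{\mathcal A}+\mathcal C^\mu$.
4. If $\Phi=\sum\gamma^j\Phi_j(t)$ is holomorphic near $\gamma=0$ and bounded in $S^{-1/4}$, then $\mathcal T\Phi-\sum_{j<J}\gamma^j\mathcal T\Phi_j\in\mathcal C^{J/2-3/4}$.

*Proof.* (1) It suffices to treat noninteger $\mu>-1$, without the loss $\epsilon$. For $\mu<0$, split the integral at $t=1/|\lambda|$ and integrate by parts beyond that point. This gives $\mathcal Tg=O(|\lambda|^\mu)$. Derivatives obey the same bound, because $\lambda\partial_\lambda$ corresponds to $-\partial_t\,t$. For $\mu>0$, apply this to $t^{\lceil\mu\rceil}g$ and integrate in $\lambda$.

Conversely, the same bounds show that the Fourier transform of $\chi g$ is the locally integrable function $\mathcal Tg$. It is smooth away from $0$ and decays rapidly with all derivatives. So it is a Schwartz function plus a compactly supported element of $\mathcal C^\mu$. Decompose the latter dyadically. The piece with $|\lambda|\asymp2^{-i}$ has inverse transform $O(2^{-i(1+\mu)}(1+2^{-i}t)^{-N})$ for every $N$, and so do its $t\partial_t$ derivatives. Summing gives $O(t^{-1-\mu})$.

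(2) For $-1<\operatorname{Re}\mu<0$,
$$\mathcal T[t^{-1-\mu}]=\Gamma(-\mu)\lambda^\mu-\int_0^2(1-\chi)\,t^{-1-\mu}e^{-\lambda t}\,dt.\tag{4.1}$$
The last integral is entire in $\lambda$. It continues meromorphically in $\mu$, with simple poles at $0,1,2,\dots$. Continue (4.1) and compare Laurent coefficients in $\mu$.

(3) This follows from (1) and (2).

(4) The Taylor remainder is $\gamma^J$ times a family that is bounded in $S^{-1/4}$, together with its $\gamma$ derivatives. Apply the bounds from (1) with $\mu=-3/4$. ∎

### 4.3. An exact identity

Put $\mu_*=p-1+N_*=(\bar r+k-2)/2$.

**Lemma 11.** There is a function $g(\gamma,t)$, holomorphic near $\gamma=0$ and bounded in $S^{-2}$, such that
$$\mathcal T[e^{(\eta-\nu)s}]+\gamma^{k-1}\mathcal T[e^{(\eta-\nu)s}g]\in\hat{\mathcal A}_0+\mathcal C^{\mu_*}.\tag{4.2}$$
For every $N$, each Taylor coefficient of $g$ equals, modulo $S^{-N}$, a polynomial in $\dot s,\ddot s,\dots$ without constant term.

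*Proof.* Define
$$\mathcal M(t)=\int e^{(\eta-\nu)x}\mathbf e^*(\nu)\,u(x+ct,t)\,dx,$$
$$Q(\nu,t)=\int e^{(\eta-\nu)x}\mathbf e^*(\nu)\,[f(U)-f'(0)U]\,dx.$$
Since $|\omega U|\le C\rho$ and $0<\operatorname{Re}\nu<\eta$, we have $|\mathcal M(t)|\le C_\nu|e^{(\eta-\nu)s}|\to0$. Testing (1.1) gives $\dot{\mathcal M}=\lambda\mathcal M+e^{(\eta-\nu)s}Q$. Hence
$$\int_0^\infty e^{-\lambda t+(\eta-\nu)s(t)}Q(\nu,t)\,dt=-\mathcal M(0).\tag{4.3}$$

The function $Q$ extends holomorphically to $|\nu|<\eta/2$, because $f(U)-f'(0)U=O(\rho^2\omega^{-2})$. Expanding in $w$ and using Lemma 9,
$$Q=Q_0(\nu)+\dot s\,Q_1(\nu)+Q_2(\nu,t),$$
where $Q_2$ has the properties claimed for $g$. For $\nu>0$, the equation for $q$ and (H2) give
$$Q_0=-\Lambda(\nu)\int e^{(\eta-\nu)x}\mathbf e^*(\nu)\,q\,dx=-d\,\nu^{1-k}(1+O(\nu)).$$

Insert $\chi(t)$ in (4.3), and integrate the $Q_1$ term by parts. Up to a holomorphic function of $\gamma$, we obtain
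$$\Big(Q_0+\frac{\lambda Q_1}{\eta-\nu}\Big)\mathcal T[e^{(\eta-\nu)s}]+\mathcal T[e^{(\eta-\nu)s}Q_2]=-\mathcal M(0).$$
The first factor is $\gamma^{1-k}$ times a nonvanishing holomorphic function. Dividing by it gives (4.2), provided that
$$\mathcal M(0)\in\mathbb C[\gamma]+\mathcal C^{(\bar r-1)/2}.$$

To check this, note that the integral over $x<0$ is holomorphic. On $x>0$, subtract from $e^{-\nu x}$ its Taylor terms of degree less than $\bar r-1$. Since $\operatorname{Re}\nu\ge|\nu|/2$, the remainder and its $\nu\partial_\nu$ derivatives are $O(|\nu x|^{\bar r-1-\epsilon})$ for small $\epsilon>0$. This is integrable against $e^{\eta x}|u_0|\le C\rho^{-\bar r}$. ∎

### 4.4. Existence of the expansion

We prove by induction, up to $N=N_*$, that
$$e^{\eta s}\in\mathcal A+S^{-p-N},\qquad s\in\mathcal A+S^{-N}.\tag{4.4}$$
This holds for $N=0$. Assume it for $N$, and put $N'=\min(N+\frac12,N_*)$. Expand both transforms in (4.2) by Lemma 10(4), with $J$ large.

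The Taylor coefficients $\Phi_j$ of $e^{(\eta-\nu)s}$ are $e^{\eta s}$ times polynomials in $s$. So they lie in $\mathcal A+S^{-p-N}$. For $j\ge1$, Lemma 10(3) gives
$$\gamma^j\mathcal T\Phi_j\in\hat{\mathcal A}+\mathcal C^{p+N-1/2}.$$
The Taylor coefficients of $e^{(\eta-\nu)s}g$ lie in $S^{-2}\cap(\mathcal A+S^{-p-N-1})$. Their transforms are bounded and lie in $\hat{\mathcal A}+\mathcal C^{p+N}$. After multiplication by $\gamma^{k-1}$, they also lie in $\hat{\mathcal A}+\mathcal C^{p+N-1/2}$.

The only remaining term is $\mathcal T\Phi_0=\mathcal T[e^{\eta s}]$. It must therefore lie in $\hat{\mathcal A}+\mathcal C^{p-1+N'}$. By Lemma 10(3), $e^{\eta s}\in\mathcal A+S^{-p-N'}$.

Since $N'>0$ and $e^{\eta s}\asymp t^{-p}$, the leading term has the form $e^{\eta x_\infty}t^{-p}$, with no logarithm. Expanding $\log(t^pe^{\eta(s-x_\infty)})$ gives (4.4) for $N'$.

After finitely many steps we reach $N_*$. This proves the expansion in Theorem 2, with all its derivatives.

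### 4.5. The coefficients

The Taylor coefficients of $e^{(\eta-\nu)s}g$ lie in $S^{-p-2}$. So (4.2) and Lemma 10 give
$$\mathcal T[e^{(\eta-\nu)s}]\in\hat{\mathcal A}_0+\mathcal C^{\min(\mu_*,\,p+1/2)}.\tag{4.5}$$
The absence of logarithms in (4.5) determines the coefficients, as in [BBD2].

The values in Theorem 2 can be written as
$$\eta\sigma_1=\frac{(-1)^{k+1}p\,\Gamma(1-p)}{\eta\sqrt d},\qquad\eta\sigma_2=\frac{p^2\Theta}{\eta^2d},\qquad\Theta=1+p(k-2\log2)-\frac{\eta d_3}{2d}.$$
We first check that (4.5) holds with $s$ replaced by
$$s_*=x_\infty-\frac p\eta\log t+\sigma_1t^{-1/2}+\sigma_2t^{-1}\log t.$$

Put $y=\nu/\eta$, so that $\sqrt\lambda=\eta\sqrt d\,y\,\big(1+\frac{\eta d_3}{2d}y+O(y^2)\big)$. We may drop the holomorphic factor $e^{(\eta-\nu)x_\infty}$. We have
$$e^{(\eta-\nu)(s_*-x_\infty)}=t^{-p+py}\big[1+(1-y)\eta\sigma_1t^{-1/2}\big]+t^{-p-1}\big[\eta\sigma_2\log t+\tfrac12\eta^2\sigma_1^2\big]+\Phi,$$
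where $\Phi_0\in S^{-p-3/2}$ and $\Phi_j\in S^{-p-1}$ for $j\ge1$.

Apply Lemma 10 and (4.1). The continued integrals in (4.1) are meromorphic in $\gamma$, with at most a simple pole. Modulo $\hat{\mathcal A}_0+\mathcal C^{p+1/2}$, the transform is therefore
$$\lambda^{p-1-py}\,\Psi(y)-\eta\sigma_2\Gamma(-p)\,\lambda^p\log\lambda,\tag{4.6}$$
where
$$\Psi(y)=\Gamma(1-p+py)+(1-y)\,\eta\sigma_1\,\Gamma(py-k)\sqrt\lambda$$
is holomorphic near $0$. For $k=0,1$,
$$\Gamma(py-k)=\frac{(-1)^k}{py}\Big(1+py\,\frac{\Gamma'}\Gamma(k+1)+O(y^2)\Big),$$
$$\frac{\Gamma'}\Gamma(1-p)-\frac{\Gamma'}\Gamma(k+1)=k-2\log2.$$
These give $\Psi(y)=\Gamma(1-p)\,\Theta\,y+O(y^2)$.

Now expand $\lambda^{-py}=1-py\log\lambda+\cdots$. Modulo the same space, the first term of (4.6) is
$$-\frac{p\,\Gamma(1-p)\,\Theta}{\eta^2d}\,\lambda^p\log\lambda=\eta\sigma_2\Gamma(-p)\,\lambda^p\log\lambda.$$
It cancels the second term. So $s_*$ satisfies (4.5).

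Finally we compare $s$ with $s_*$. Let $j\in\{1,2\}$ with $j/2<N_*$. Suppose that
$$s-s_*\in t^{-j/2}P(\log t)+S^{-j/2-\epsilon}$$
for a polynomial $P$ and a small $\epsilon>0$. Subtract the two versions of (4.5) and use Lemma 10(1) and (4). This gives
$$\mathcal T[t^{-p-j/2}P(\log t)]\in\hat{\mathcal A}_0+\mathcal C^{p-1+j/2+\epsilon}.$$

For $j=1$ the supposition holds by §4.4. The exponent $p-1+j/2=k$ is an integer, so Lemma 10(2) forces $P=0$. If $N_*>1$, the supposition then holds for $j=2$, and Lemma 10(2) forces $P$ to be constant. This proves Theorem 2. ∎

## 5. End of the proof of Theorem 1

The expansion with $\bar r=r$ gives the stated form of $\sigma$, and $\dot s=-p/(\eta t)+o(1/t)$.

**Part (b).** Lemma 9 gives the expansion with $q_1=-p\,\omega^{-1}\mathcal L^{-1}\phi$. Suppose the lower bound fails along a sequence $t_i\to\infty$. Then there are shifts $X_i$ with
$$q(\cdot-X_i)-q=q_1/t_i+o(1/t_i)\quad\text{in }L^\infty.$$
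This forces $X_i=O(1/t_i)$, and hence $q_1\in\mathbb Rq'$. That contradicts $\mathcal L(\omega q_1)=-p\phi\ne0$.

**Part (c).** For $x,t>0$ and large $R$, set
$$v_R(x,t)=R^{k+1}\big(e^{\eta(s-x_\infty)}\omega U\big)(Rx,R^2t).$$
By (3.7), the functions $v_R$ and their first derivatives are locally bounded, uniformly in $R$. By (1.1),
$$\partial_tv_R=R^2A(R^{-1}\partial_x)v_R+o(1)$$
locally uniformly.

Dividing by $R^2$ shows that any limit point takes values in $\ker A(0)$, so it has the form $v\,\mathbf e_0$. Next apply to the equation the quadratic Taylor polynomial of $\mathbf e^*$, evaluated at $R^{-1}\partial_x$. Since $\mathbf e^*(\nu)A(\nu)=d\nu^2\mathbf e_0^*+O(\nu^3)$, passing to the limit in distributions gives $v_t=dv_{xx}$.

By part (a), $v=t^{-p}x^k+O(x^{k+2})$ as $x\to0$, locally uniformly in $t$. So $v-t^{-p}x^ke^{-x^2/4dt}$ solves the heat equation and is $O(x^2)$. Its extension by zero to $x<0$ is a distributional solution. It is therefore analytic in $x$, and so it vanishes.

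Setting $t=1$ in the scaled variables proves (c) on each region $\epsilon\sqrt t\le x\le\sqrt t/\epsilon$. For $x\le\epsilon\sqrt t$, part (a) bounds the quantity in (c) by $C(\epsilon^2+1/t)$. For $x\ge\sqrt t/\epsilon$, Proposition 8 and (2.9) give $|\omega U|\le Ch/a$, so the quantity is $O(\epsilon)$ for large $t$. Letting $\epsilon\to0$ completes the proof. ∎
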